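\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Fork}{\operatorname{FORK}}
\newcommand{\Tie}{\operatorname{TIE}}
\newcommand{\Short}{\operatorname{SHORT}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Universality in thin rectangles]{Tracy--Widom universality for last-passage percolation in all polynomially thin rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study last-passage percolation on $\Z^2$ with arbitrary nondegenerate i.i.d.\ weights having finite moments of all orders. For every $a<1$, we prove that the passage time across an $N\times N^a$ rectangle has GUE Tracy--Widom fluctuations about the time-constant, and that it converges to the Airy process as the endpoint varies. This was known for $a<3/7$. The proof starts from an exact identity for passage-time increments, which shows that they are nearly Brownian at every polynomial scale. Nothing is assumed about the limit-shape.
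\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Give the vertices of $\Z^2$ i.i.d.\ weights $\omega_x$ with distribution $F$, mean $m$ and variance $\sigma^2>0$. For $u\le v$, the \textbf{last-passage time} $G(u,v)$ is the largest total weight of an up/right path from $u$ to $v$. Its growth rate $g_F(x)=\lim_N G(0,\lfloor Nx\rfloor)/N$ is the \textbf{time-constant}, which is concave and $1$-homogeneous. For exponential and geometric weights,
\[
g_F(x,y)=m(x+y)+2\sigma\sqrt{xy},
\]
and Johansson \cite{J} showed that $G$ has GUE Tracy--Widom fluctuations. The \textbf{universality conjecture} asserts the same limit law for all sufficiently light-tailed $F$.

For general $F$, progress has come from directions near an axis. Martin \cite{M04} proved that $g_F(1,s)=m+2\sigma\sqrt s+o(\sqrt s)$ as $s\to0$. Bodineau and Martin \cite{BM} and Baik and Suidan \cite{BS} obtained the Tracy--Widom law in an $N\times n$ rectangle with $n=N^a$ and $a$ small. The range in \cite{BM} is $a<3/7$ when all moments are finite. These proofs replace each row by a Brownian motion. The replacement costs about one unit per row, and the total cost $n$ must be smaller than the fluctuation $N^{1/2}n^{-1/6}$. Even if these errors averaged like independent variables, the method would stop at $a=3/4$.

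The solvable models have a second special feature: their Busemann increments along a down/right path are independent. Alevy and Krishnan \cite{AK} asked how much of this survives for general $F$. They related the covariance of adjacent increments to the time-constant, and explained how a diffusive bound on sums of increments would lead to the KPZ scaling relations. Such arguments also need curvature of the limit-shape. Differentiability was recently proved \cite{JRS}, following \cite{OA}, but curvature remains a hypothesis in work on lattice fluctuations; see \cite{AB}.

We prove the Tracy--Widom law for every $a<1$ (Theorem \ref{thm:main}). There are three steps.
\begin{enumerate}
\item We write the effect of moving an endpoint by one column as a sum of local terms. A term vanishes unless two nearly optimal paths separate at its location. Two geodesics separate only once, so the error in the Brownian approximation of the increments does not grow with the number of rows.
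\item Brownian increments force the time-constant to be quadratic on each successive scale. This supplies the curvature that we need.
\item Two growth models that nearly preserve Brownian motion, and have the same curvature, have the same large-scale fluctuations.
\end{enumerate}

Several ideas come from earlier work. Step (1) is a lattice relative of the integration-by-parts proof of invariance for the KPZ equation by Gu and Quastel \cite{GQ}; see \cite{GQX} for a link between covariances and coalescence in the directed landscape. In step (2) we locate geodesics by perturbing a slope, as in \cite{BCS}. Step (3) was suggested by the comparison of Quastel and Sarkar \cite{QS} between exclusion processes with a common invariant measure. We also use Newman's straightness argument \cite{N} and the local comparison of Cator and Pimentel \cite{CP}.

We do not reach fixed directions, and we do not determine the signs of the covariances considered in \cite{AK}.

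\begin{question}
Does the relative error in Theorem \ref{thm:brownian}(b) tend to zero as $L\to\infty$ with $\delta$ fixed, once the variance is suitably renormalized?
\end{question}

\section{Main Results}

We assume throughout that $\E|\omega_0|^p<\infty$ for every $p$. Let $\mathcal A$ be the stationary Airy$_2$ process, whose one-point distribution is $F_{GUE}$.

\begin{theorem}\label{thm:main}
Fix $a\in(0,1/2)$, and let $N\to\infty$ with $N^a\le n\le N^{1-a}$. Put $u_x=(\lfloor N+2xNn^{-1/3}\rfloor,n)$. Then
\[
\frac{G((1,1),u_x)-g_F(u_x)}{\sigma N^{1/2}n^{-1/6}}\ \Longrightarrow\ \mathcal A(x),\qquad x\in\R,
\]
in finite-dimensional distributions. In particular, the limit at $x=0$ is $F_{GUE}$.
\end{theorem}

\begin{remark}
Atoms are allowed, and no density or convexity is required. The theorem covers the Bernoulli, uniform, $\chi^2$ and lognormal weights simulated in \cite{AK}.
\end{remark}

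Theorem \ref{thm:main} follows from the three theorems below, which are best stated in Brownian units. All paths between two points have the same length, so we may take $m=0$ and $\sigma=1$. Let $\delta>0$ be small; eventually $\delta=n/N$. A \textbf{site} $(x,t)\in\delta\Z\times\Z_{\ge0}$ lies in \textbf{column} $x$ and \textbf{row} $t$. Real columns are rounded down. For $t\ge1$ its weight is $w(x,t)=\sqrt\delta\,\omega_{(x/\delta,t)}$. From now on $G$ refers to these weights, and
\[
g(x,t)=\sqrt\delta\,g_F(x/\delta,t),\qquad f(\lambda)=\sup_{x\ge0}\{g(x,1)-\lambda x\}.
\]
Let $h_0$ be an independent two-sided Brownian motion with drift $\lambda\in[1/2,2]$ and $h_0(0)=0$. Its increments are the weights of row $0$. Define
\[
h_t(x)=\max_{y\le x}\{h_0(y)+G((y,1),(x,t))\},\qquad e_t(\lambda)=\E h_t(0).
\]
Thus a path to $(x,t)$ arrives from $-\infty$ along row $0$. It is \textbf{$\tau$-optimal} if its value is at least $h_t(x)-\tau$. Its sites in a given row form its \textbf{run} in that row.

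A quantity is \textbf{negligible} if it is $O(\delta^D)$ for every $D$. An event holds \textbf{w.o.p.} (with overwhelming probability) if its complement has negligible probability. We write $X\prec Y$ if $|X|\le\delta^{-\e}Y$ w.o.p.\ for every $\e>0$. All such estimates are uniform in their parameters.

\begin{theorem}\label{thm:brownian}
For each $A$ there is $c>0$ such that the following hold for $t\le\delta^{-A}$ and small $\delta$.
\begin{enumerate}
\item[(a)] $h_t(x)-h_t(0)-\lambda x\prec\sqrt{|x|}$ for $x\in\delta\Z$ with $|x|\le\delta^{-A}$.
\item[(b)] For $1\le L\le\delta^{-A}$, the process $L^{-1/2}(h_t(Lx)-h_t(0)-\lambda Lx)$, $0\le x\le1$, is within $\delta^c$ of standard Brownian motion in the Wasserstein distance for the supremum norm.
\end{enumerate}
\end{theorem}

This is a finite-volume form of the diffusive behavior sought in \cite{AK}. Next, let $\lambda_*$ minimize $f(\lambda)+\lambda$, so that $g(1,1)=f(\lambda_*)+\lambda_*$.

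\begin{theorem}\label{thm:curvature}
For $0<a<A$ there is $c>0$ such that, for $\delta^{-a}\le t\le\delta^{-A}$ and $|\eta|\le\delta^{-c}t^{-1/3}$, both $tf(\lambda_*+\eta)$ and $e_t(\lambda_*+\eta)$ equal
\[
t\big(f(\lambda_*)-\eta+\eta^2\big)+O(\delta^ct^{1/3}).
\]
If $|\lambda-\lambda_*|\le t^{-1/3}/4$, then $1$-optimal paths to $(t,t)$ stay within $\prec t^{2/3}$ of the diagonal in rows $1,\dots,t$, and $h_t(t)-\E h_t(t)\prec t^{1/3}$.
\end{theorem}

Finally, define
\[
\cL_n(y,x)=n^{-1/3}\big[G((n^{2/3}y,1),(n+n^{2/3}x,n))-g(n,n)-\lambda_*n^{2/3}(x-y)\big].
\]
Define $\cB_n$ in the same way for Brownian last-passage percolation, with $g(n,n)=2n$ and $\lambda_*=1$. We write $\cL_n\fh(x)=\sup_y\{\fh(y)+\cL_n(y,x)\}$, and likewise for $\cB_n$.

\begin{theorem}\label{thm:comparison}
Let $\delta\to0$ with $\delta^{-a}\le n\le\delta^{-A}$, and let $\fh$ be an independent standard two-sided Brownian motion. For any finitely many points $y_j,x_j$ and any bounded continuous $\Phi$,
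\[
\E\,\Phi\big(\fh(y_j),\cL_n\fh(x_j)\big)-\E\,\Phi\big(\fh(y_j),\cB_n\fh(x_j)\big)\to0.
\]
\end{theorem}

The facts (B1)--(B4) that we need about the Brownian model are listed in Appendix \ref{app:brownian}.

\section{Proofs}

We write $\Lambda=\delta^{-\e}$, where $\e>0$ is chosen last and is as small as needed. Exponents $c>0$ may depend on $A$, and exponents $C$ do not depend on $\e$. Union bounds are over polynomially many events. Our random variables have moments bounded by powers of $1/\delta$, so events of negligible probability contribute negligibly to expectations. We omit these contributions.

Columns far to the left can also be ignored. For $r$ larger than a suitable power of $1/\delta$, a detour of length $r$ gains at most $r^{2/3}$ times the number of rows, except with probability $O(r^{-D})$, and it loses order $r$ to the drift of $h_0$. This also justifies the infinite sums below.

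\subsection{Preliminary estimates}

By the strong approximation theorem \cite{Sa}, each row can be coupled to a Brownian motion so that their partial sums differ by $\prec\sqrt\delta$ over any polynomial range. With (B1), this gives
\begin{equation}\label{eq:crude}
G((y,r+1),(x,t))-2\sqrt{(x-y)(t-r)}\prec\sqrt{x-y}+\sqrt\delta\,(t-r).
\end{equation}

\begin{lemma}\label{lem:steep}
W.o.p., every $1$-optimal path meets at most $\Lambda$ rows within horizontal distance $10$ of its endpoint. Its runs in rows $t\ge1$ have length $\prec1$. Moreover, $h_t(x)-h_t(y)\prec\sqrt{|x-y|}$ for columns with $|x-y|\le10$.
\end{lemma}

\begin{proof}
Let $D(r)$ be the horizontal displacement of the path in its top $r$ rows. By \eqref{eq:crude}, $D(t)$ nearly maximizes $2\sqrt{Dt}-\lambda D$. Hence $D(t)\prec t$, and $D(t)/t-\lambda^{-2}\prec t^{-1/4}+\delta^{1/4}$ when $t\ge\Lambda^{1/2}$.

Split the top $r$ rows into two halves, and apply \eqref{eq:crude} to the halves and to the whole. As long as $D(r)/r\in[1/5,5]$ and $r\ge\Lambda^{1/2}$, strict concavity of the square root gives
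\[
\frac{D(\lceil r/2\rceil)}{\lceil r/2\rceil}-\frac{D(r)}{r}\prec r^{-1/4}+\delta^{1/4}.
\]
There are $O(\log(1/\delta))$ halvings, so these changes have sum $o(1)$. Thus $D(r)$ is of order $r$ for all $r\ge\Lambda^{1/2}$. This proves the first two claims, since initial parts of the path are also $1$-optimal.

For $y<x$, the increment $h_t(x)-h_t(y)$ is at least the weight of $(y,x]$ in row $t$. It is at most a passage time across $(y,x]$ through $\Lambda$ rows. Now use \eqref{eq:crude}.
\end{proof}

\begin{lemma}[Tilting]\label{lem:tilt}
Take at most $\Lambda$ rows and a bounded interval of columns. On these rows let $\beta_r$ be deterministic piecewise linear functions with $\sum_r\int(\beta_r')^2\le1$. There is an environment $\tilde w$, equal to $w$ outside this block, with the following properties. W.o.p., the partial sums of $\tilde w-w$ in row $r$ are within $\Lambda\sqrt\delta$ of the increments of $\beta_r$. Up to negligible mass, the law of $\tilde w$ is at most $\Lambda$ times the law of $w$.
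\end{lemma}

\begin{proof}
Couple the rows to Brownian motions $B_r$. Sample $\tilde w$ from the conditional law of the weights given the Brownian motions, evaluated at $B_r+\beta_r$. The Cameron--Martin density is at most $\Lambda$ w.o.p.\ under either law.
\end{proof}

\subsection{An identity for increments}

Fix $T\le\delta^{-A}$ and sites $p_1,\dots,p_d$, with $d\le1/\delta$. These are \textbf{top points} in row $T$, listed from left to right, except that $p_1$ and $p_d$ may be \textbf{bottom points} $(x_-,0)$ and $(x_+,0)$. In that case we assume that w.o.p.\ all $1$-optimal paths to the top points leave row $0$ in $[x_-+1,x_+-1]$.

Split the list into an initial part $\mathcal I$ and a final part $\mathcal J$. Let $X_j$ be the value of $h$ at $p_j$. Let $X^+$ be the corresponding vector after the points of $\mathcal J$ are moved one column to the right. Put $\partial=\sum_{j\in\mathcal J}\partial_j$. For a smooth function $\Psi$ that is unchanged when a constant is added to all coordinates, set
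\[
\mathcal R=\E\Psi(X^+)-\E\Psi(X)-\lambda\delta\,\E\,\partial\Psi(X).
\]

\begin{prop}\label{prop:stein}
\leavevmode
\begin{enumerate}
\item[(a)] For two top points and $\Psi=(X_2-X_1-a)^{2q}$, with $a$ polynomially bounded, we have $\mathcal R\prec\delta\,\E(1+|X_2-X_1-a|)^{2q-2}$.
\item[(b)] Suppose that the top points of $\mathcal I$ are at distance at least $\delta^{1/200}$ from those of $\mathcal J$. Suppose that the second and third partial derivatives of $\Psi$ are bounded by $M$, and the first by $\delta^{-A}M$. Then
\[
\mathcal R=\tfrac\delta2\,\E\,\partial^2\Psi(X)+O(d^3M\delta^{1+c}).
\]
\end{enumerate}
\end{prop}

We first express $\mathcal R$ as a sum of local terms. For a top point, put $\rho_j^t(x)=G((x,t+1),p_j)$. When $t$ is the row of $p_j$, let $\rho_j^t$ be $0$ in the column of $p_j$ and $-\infty$ elsewhere. A profile $H$ in row $t$ determines the values
\[
X_j(H)=\max_x\{H(x)+\rho_j^t(x)\}.
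\]
When $t\ge1$, we freeze the bottom values at $h_0(x_-)$ and $h_0(x_++\delta)$.

Let $H=h_t$, and abbreviate $w(x)=w(x,t)$. For each column $z$, define profiles indexed by $(u,v)\in\R^2$. They equal $H(x)$ for $x<z$ and $u$ at $x=z$. For $x>z$ they equal
\begin{equation}\label{eq:family}
\max\Big\{v+\sum_{y=z+2\delta}^{x+\delta}w(y),\ \max_{z+2\delta\le y'\le x+\delta}\Big[h_{t-1}(y')+\sum_{y=y'}^{x+\delta}w(y)\Big]\Big\},
\end{equation}
where the second entry is omitted if $t=0$. On this family, $X$ is a piecewise linear function of $(u,v)$. Let $\triangle_z$ be the oriented triangle with successive vertices
\[
(H(z),H(z+\delta)),\qquad(H(z+\delta),H(z+\delta)),\qquad(H(z),H(z)),
\]
and put
\[
A_{ij}(z,t)=\int_{\triangle_z}\partial_i\partial_j\Psi(X)\,dX_i\wedge dX_j .
\]

\begin{lemma}\label{lem:identity}
Up to a negligible error, $\mathcal R=\sum_{t=0}^T\sum_z\sum_{i\in\mathcal I,\,j\in\mathcal J}\E A_{ij}(z,t)$.
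\end{lemma}

\begin{proof}
Let $\tau_z$ delete entry $z$ of a sequence and move the later entries one column left. The profiles $\tau_{z+\delta}H$ and $\tau_zH$ differ only at $z$. Join them by a segment. As $z$ decreases from $+\infty$ to $-\infty$, these segments form a curve from $H$ to its translate. Let $I_t$ be the expected integral along this curve of the form
\[
\alpha=\sum_{j\in\mathcal J}\partial_j\Psi(X)\,dX_j,\qquad\text{for which}\qquad d\alpha=\sum_{i\in\mathcal I,\,j\in\mathcal J}\partial_i\partial_j\Psi\,dX_i\wedge dX_j .
\]
In row $T$ the coordinates move one at a time, from right to left. So if there are no bottom points, $I_T=\E\Psi(X^+)-\E\Psi(X)$.

Let $t\ge1$. Put $b_z=\tau_zH$, and let $a_z$ be the profile in row $t$ computed from $\tau_zh_{t-1}$ and the weights $\tau_zw$. In the family \eqref{eq:family}, the profiles $b_{z+\delta}$, $b_z$ and $a_{z+\delta}$ are the three vertices of $\triangle_z$. The profile $a_z$ is the point of the diagonal $u=v$ with value
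\[
w(z+\delta)+\max\{H(z-\delta),h_{t-1}(z+\delta)\}.
\]
The integral of $\alpha$ over $\partial\triangle_z$ is therefore its integral around
\begin{equation}\label{eq:loop}
b_{z+\delta}\to b_z\to a_z\to a_{z+\delta}\to b_{z+\delta}.
\end{equation}
The last edge is the reverse of the second edge of the loop for $z+\delta$. These edges cancel in the sum over $z$. The first edges add up to $I_t$.

Consider the edge from $a_{z+\delta}$ to $a_z$. In one slot, it replaces $(h_{t-1}(z),w(z))$ by $(h_{t-1}(z+\delta),w(z+\delta))$. The corresponding segment for $I_{t-1}$ makes the same change in $h_{t-1}$, but keeps the weight of the slot. Both moves act through a single real parameter, the value at $(z,t)$. So each integral is the difference of a primitive at the two endpoints. The weights of row $t$ are i.i.d.\ and independent of the other rows. Hence the initial configurations of the two moves have the same law, and so do the final ones. The expected integrals agree, and Stokes' theorem gives
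\[
I_t-I_{t-1}=\sum_z\E\int_{\triangle_z}d\alpha .
\]

For $t=0$, let $a_z$ be $h_0$ with the increment $w(z)$ deleted and the values left of $z$ unchanged. The edge from $a_{z+\delta}$ to $a_z$ resamples one increment, so its expected integral is zero. One uncancelled edge $b_z\to a_z$ remains as $z\to-\infty$. It subtracts $w(z)$ from every $X_j$ and contributes $-\lambda\delta\,\E\,\partial\Psi(X)$. Summing over $t$ proves the identity.

If bottom points are present, then w.o.p.\ the curve in row $0$ moves $X_d$ first, then the top values, and $X_1$ last. Its middle part is the curve with frozen bottom values. Its first part supplies the change of $\Psi$ that is missing from $I_T$, and its last part contributes nothing to $\alpha$. So the identity persists.
\end{proof}

\subsection{Counting forks: Proof of Proposition \ref{prop:stein}}

Fix $i\in\mathcal I$ and $j\in\mathcal J$. Call $p=(z,t)$ a \textbf{$\tau$-fork} if there are $\tau$-optimal paths $\pi_i,\pi_j$ to $p_i,p_j$ that agree up to $p$ and are disjoint afterwards, with $\pi_j$ continuing to the right. The path $\pi_i$ may end at $p$. Their common part can always be taken optimal. Put $K=\Lambda^4\sqrt\delta$.

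By Lemma \ref{lem:steep}, $\triangle_z$ has area $\prec\delta$, and its profiles are within $\prec\sqrt\delta$ of $H$. Suppose $A_{ij}(z,t)\ne0$. On a set of positive area, one of $X_i,X_j$ then uses $u$ and the other uses $v$, with strict preferences. The continuations of their optimal paths above row $t$ are disjoint, since otherwise we could exchange tails. By planarity, or by the assumption on bottom points, it is $X_i$ that uses $u$. Hence, w.o.p.,
\begin{equation}\label{eq:local}
A_{ij}(z,t)\ne0\quad\Longrightarrow\quad(z,t)\text{ is a $K$-fork}.
\end{equation}

We use three lengths and one further tolerance:
\[
\ell_1=\delta^{8/100},\qquad\ell_2=\delta^{4/100},\qquad\ell_3=\delta^{1/100},\qquad\tau_2=\Lambda^2\sqrt{\ell_2}.
\]
Let $I$ range over the intervals $[k,k+1)$. Define the following events.
\begin{itemize}
\item $\Fork_\tau(I,t)$: the set $I\times\{t\}$ contains a $\tau$-fork.
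\item $\Tie_{\tau,\ell}(I,t)$: $\Fork_{\ell_3}(I,t)$ holds, and there are two $\tau$-optimal paths to the same point, $p_i$ or $p_j$, one containing and one avoiding some segment $S$ of row $t$. Here $S$ belongs to a fixed grid of mesh $\ell$ and lies within distance $2$ of $I$.
\item $\Short(I,t)$: $\Fork_{\ell_3}(I,t)$ holds, and some $2\tau_2$-optimal path to $p_i$ has a run of length at most $2\ell_3$ near $I$, in a row $r\in\{t,t+1\}$ with $r\ge1$.
\end{itemize}
Multiplying the tolerances by constants will not affect our estimates. Write $\Prob^W(E)=\E[W;E]$, where $W=1$ or $W=(1+|X_2-X_1-a|)^{2q-2}$. The tilts below change $X$ by at most $1$, so they change $W$ by a bounded factor.

\begin{lemma}\label{lem:forks}
Fix $b>0$.
\begin{enumerate}
\item[(a)] If $K\le\tau\le\delta^b$, then $\sum_{I,t}\Prob^W(\Fork_\tau(I,t))\le\Lambda^C\E W$.
\item[(b)] Let $E$ be one of the three events, with tolerances at least $10K$, and let $E'$ have doubled tolerances. Then
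\[
\sum_{z\in I}\Prob^W\big((z,t)\text{ is a $K$-fork},\ E\big)\le\Lambda^C\Prob^W(E').
\]
\item[(c)] If $\tau\ge K$ and $100\tau^2\le\ell\le\ell_3$, then $\sum_{I,t}\Prob(\Tie_{\tau,\ell}(I,t))\le\Lambda^C\tau\ell^{-3/2}$.
\item[(d)] $\sum_{I,t}\Prob(\Short(I,t))\le\delta^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:steep}, the common part of $\pi_i$ and $\pi_j$ contains a horizontal grid segment $S$ of length $1/(3\Lambda)$, within one unit and $\Lambda$ rows of the fork. Use Lemma \ref{lem:tilt} to add a total of $20\tau$ uniformly along $S$. The tilted environment belongs to the following event $E_S$: every $2\tau$-optimal path to $p_i$ or $p_j$ covers more than half of $S$, and some $2\tau$-optimal pair has no common site more than two units to the right of $S$.

If $E_S$ and $E_{S'}$ both hold, the pair given by $E_{S'}$ shares a site of $S$, and conversely. So $S$ and $S'$ are within three units horizontally. One path covers more than half of every such segment, so at most $\Lambda^C$ of the events $E_S$ hold at once. Each $S$ is associated with at most $\Lambda^C$ pairs $(I,t)$. This proves (a).

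(b) Let $\beta$ be the tent centered at $z$ with height $4K$ and half-width $32\Lambda K^2$. Tilt by $\beta$ in each of the $\Lambda$ rows ending with row $t$, or in all rows up to $t$ if there are fewer. The gains of a path telescope. Up to an error $\Lambda^2\sqrt\delta$, the total is $\beta$ at its exit from row $t$, minus $\beta$ at its entrance to the lowest tilted row. By Lemma \ref{lem:steep}, $\pi_i$ gains $4K$. Paths leaving row $t$ outside the tent gain at most the error. So in the tilted environment $E'$ holds, and every optimal path to $p_i$ leaves row $t$ within the tent. In any environment, at most $\Lambda^C$ columns $z$ have this last property.

(c) Fix $S$ and the endpoint. Let $\Delta$ be the best value of a path containing $S$ minus the best value of a path avoiding $S$. On the tie event, $|\Delta|\le\tau$. Adding $4k\tau$ along $S$ gives $|\Delta-4k\tau|<2\tau$. For $1\le k\le\sqrt\ell/(4\tau)$ these events are disjoint, and each retains a fork with tolerance $O(\sqrt{\ell_3})$. Apply Lemma \ref{lem:tilt}, average over $k$, sum over the $O(1/\ell)$ segments, and use (a).

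(d) Let $u_1>\dots>u_J$ be the dyadic numbers in $[\ell_3^{1/2},\ell_3^{1/4}]$. Thus $J$ is of order $\log(1/\delta)$. We first show that, for a constant $C_1=C_1(A)$ and outside an event of probability $\delta^{10A+10}$, every relevant $(x,r)$ satisfies
\begin{equation}\label{eq:regular}
h_{r-1}(x)-h_{r-1}(x-u_k)\le C_1\sqrt{u_k}\quad\text{for at least $J/2$ indices $k$}.
\end{equation}
Take the Brownian approximations of the $2\Lambda$ rows ending with row $r-1$. Let $\hat h$ be their output from an independent Brownian input of drift $\Lambda^2$. By (B1), a geodesic of $\hat h$ descends through all these rows within one horizontal unit. By Lemma \ref{lem:steep}, a geodesic of $h_{r-1}$ does not descend through them within ten units. So the geodesic of $\hat h$ to $x-u_k$ meets the geodesic of $h_{r-1}$ to $x$. Exchanging tails gives
\[
h_{r-1}(x)-h_{r-1}(x-u_k)\le\hat h(x)-\hat h(x-u_k)+K.
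\]
If there are fewer than $2\Lambda$ rows, the same bound holds with input $h_0(x)+\Lambda^2x$.

By (B2), $\hat h$ is a Brownian motion with drift. Its centered increments over $[x-u_k,x]$, divided by $\sqrt{u_k}$, have covariance matrix $(2^{-|k-l|/2})$, which has bounded norm. The sum of their squares thus exceeds $C'J$ with probability at most $e^{-cC'J}$ when $C'$ is large. A union bound proves \eqref{eq:regular}.

Now divide the columns near $I$ into cells of length $u_0=\delta^{c_1}$, with $c_1$ small. Suppose that the short run, in row $r$, ends in a given cell. Let $x^*$ maximize $h_{r-1}+\rho_i^r$ over that cell. This point does not depend on row $r$. By Lemma \ref{lem:steep}, the short run implies
\[
X_i\le h_{r-1}(x^*)+\rho_i^r(x^*)+\Lambda^C\sqrt{\ell_3}.
\]
Compare this with the path that runs along row $r$ from $x^*-u_k$ to $x^*$. Let $\sqrt{u_k}\,Y_k$ be the Brownian approximation of the weight of that run. We obtain $Y_k\le C_1+1$ for all indices in \eqref{eq:regular}.

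Condition on everything except row $r$ in this cell and its left neighbor. We have $Y_k=(Y_{k+1}+\xi_k)/\sqrt2$ with independent standard Gaussians $\xi_k$. Outside probability $e^{-J}$, at most $J/4$ of the $Y_k$ lie below a fixed constant $-C_2$. Reveal the variables from small scales to large scales. At each of at least $J/4-1$ indices, $Y_k$ then exceeds $C_1+1$ with conditional probability bounded below. So the conditional probability of the short run is at most $\delta^{c_2}$, with $c_2>0$ independent of $c_1$.

The unexposed weights change path values by $\prec\sqrt{u_0}$. We may therefore replace the fork event by a larger one that does not depend on them, and then apply (a). Summing over cells gives $\Lambda^C\delta^{c_2-c_1}$. Take $c_1\le c_2/2$ small enough that $u_0\ge u_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stein}]
Part (a) follows from Lemma \ref{lem:identity}, \eqref{eq:local} and Lemma \ref{lem:forks}(a),(b).

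For (b), fix $i,j$ and divide each row into stretches $U=[z_0,z_1]$ of length $\ell_2$. We average over the offset of this grid. The stretch $U$ carries the triangles with $z_0\le z<z_1$. Let $U^*$ be $U$ together with its two neighbors. Let $w^U$ be the environment with the weights of $U$ set to zero; this changes path values by $\prec\sqrt{\ell_2}$.

Call $U$ \textbf{active} if it contains a $\tau_2$-fork in $w^U$. Call it \textbf{clean} if every $\tau_2$-optimal path to $p_j$ in $w^U$ contains $U^*$. Neither property depends on the weights of $U$. By \eqref{eq:local}, only active stretches contribute.

\medskip\noindent\textit{Active stretches that are not clean.}
Such a stretch contains a $2\tau_2$-fork $p$. If $\pi_j$ contains the segment of radius $2\ell_3$ about $p$, then $\Tie_{2\tau_2,\ell_3/2}$ occurs, because a path that does not contain $U^*$ avoids one whole side of it. If the run of $\pi_j$ begins within $2\ell_3$ of $p$, then $\pi_i$ has a short run in row $t$. If it ends within $2\ell_3$ of $p$, then disjointness gives $\pi_i$ a short run in row $t+1$. The assumptions on the gap and on the bottom points exclude that either path terminates in row $t$ in this last case. By Lemma \ref{lem:forks}, these stretches contribute $O(M\delta^{1+c})$. The probability that there is any such stretch is $O(\delta^c)$.

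\medskip\noindent\textit{Clean active stretches.}
Replace $\partial_i\partial_j\Psi(X)$ by its value in $w^U$. By Lemma \ref{lem:forks}(a),(b), the total error is $\prec dM\delta\sqrt{\ell_2}$. Now condition on all weights outside $U$.

No nearly optimal path enters row $t$ inside $U^*$, since its initial part could be spliced into an optimal path to $p_j$. Thus $H(z+\delta)=H(z)+w(z+\delta)$ on $U$. Throughout $\triangle_z$ we have $X_j=X_j^0+v-H(z+\delta)$, where $X_j^0$ is the common value of $X_j$ at the profiles $b_z$. Integrating $(X_j-X_j^0)\,dX_i$ around \eqref{eq:loop} gives
\[
-\int_{\triangle_z}dX_i\wedge dX_j=c_z-c_{z+\delta}+m_z,
\]
where
\[
c_z=\int_0^{w(z)}(w(z)-r)\chi_z(r)\,dr,\qquad
m_z=\int_{w(z+\delta)}^{w(z)}\big(r-w(z)-w(z+\delta)\big)\tilde\chi_z(r)\,dr .
\]
The indicators $\chi_z,\tilde\chi_z$ record whether the optimizer for $X_i$ collects the variable weight $r$. The function $\chi_z$ does not depend on $w(z)$, and $\tilde\chi_z$ depends on neither $w(z)$ nor $w(z+\delta)$. Exchanging these two weights reverses the sign of $m_z$, so $\E m_z=0$. The remaining terms telescope to $c_{z_0}-c_{z_1}$.

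Fix optimal paths $\pi_i^*,\pi_j^*$ that agree up to a site $p^*$ and are disjoint afterwards. Call $z$ \textbf{ambiguous} if one $K$-optimal path to $p_i$ uses the horizontal edge ending at $(z,t)$ and another does not. Otherwise $\chi_z$ is constant on the range of integration, and it indicates whether $\pi_i^*$ uses that edge. Since $\E w(z)^2=\delta+O(\delta^2)$, the stretch contributes
\[
\tfrac\delta2\,\Prob\big(\pi_i^*\text{ leaves row $t$ in }[z_0,z_1)\big)
\]
to $\E(c_{z_0}-c_{z_1})$. The error is $\prec\delta\,\Prob(z_0\text{ or }z_1\text{ is ambiguous})+\delta^2$.

Outside $\Tie_{K,\ell_1}$, an ambiguous endpoint of a clean stretch lies within $4\ell_1$ of the exit of $\pi_i^*$ from row $t$. Averaging over offsets and using Lemma \ref{lem:forks}(a),(c), the sum of the errors is
\[
\prec\delta\big(\ell_1/\ell_2+K\ell_1^{-3/2}/\ell_2+\delta/\ell_2\big)=O(\delta^{1+c}).
\]

Finally, $\pi_i^*$ leaves a row in a clean stretch exactly when that stretch contains $p^*$. The stretch containing $p^*$ is active, and it is clean except with probability $O(\delta^c)$. Therefore
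\[
\sum_{z,t}\E A_{ij}(z,t)=-\tfrac\delta2\,\E\,\partial_i\partial_j\Psi(X)+O(dM\delta^{1+c}).
\]
Sum over $i,j$ and use $\sum_{i\in\mathcal I}\partial_i\Psi=-\partial\Psi$.
\end{proof}

\subsection{Brownian increments: Proof of Theorem \ref{thm:brownian}}

Let $\mu_{2q}(x)=\E(h_t(x)-h_t(0)-\lambda x)^{2q}$. Apply Proposition \ref{prop:stein}(a) with $a=\lambda x$. Changing the centering to $\lambda(x+\delta)$ cancels the drift term, up to an admissible error by Lemma \ref{lem:steep}. Thus
\[
\mu_{2q}(x+\delta)-\mu_{2q}(x)\prec\delta\,(1+\mu_{2q-2}(x)).
\]
Induction gives $\mu_{2q}(x)\prec x^q$ for $x\ge1$. Together with Lemma \ref{lem:steep}, this proves (a).

For (b), take $d$ equally spaced top points in $[0,L]$. Let $\Phi$ be a smooth function of their consecutive increments, centered and divided by $\sqrt L$. Choose one gap, of length $r_0$. For $r\le r_0$, shrink it to length $r$ by translating all points on its right. At the same time, convolve $\Phi$ in that coordinate with a Gaussian of variance $(r_0-r)/L$. The resulting function $\Psi_r(X)$ solves
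\[
\partial_r\Psi_r=-\lambda\,\partial\Psi_r-\tfrac12\partial^2\Psi_r .
\]
By Proposition \ref{prop:stein}(b), each step $r\to r+\delta$ changes its expectation by $O(d^C\delta^{1+c}/L)$, times a bound on the first four derivatives of $\Phi$. For $r\le\delta^{1/200}$ we use (a) instead. So the chosen increment may be replaced by an independent Gaussian at total cost $O(d^C\delta^c)$ times that bound. Do this for every gap.

Now take a $1$-Lipschitz functional of the path. By (a), discretizing it at $d$ points costs $\prec d^{-1/2}$. Mollifying at scale $d^{-2}$ costs $O(1/d)$ and gives derivatives of size at most $d^C$. Choosing $d$ to be a small power of $1/\delta$ proves (b). \qed

\medskip
The same proof gives a joint statement about input and output.

\begin{lemma}\label{lem:stairs}
Suppose that w.o.p.\ all $1$-optimal paths to $(0,T)$ stay, in rows $1,\dots,T$, within $W$ of the segment from $(-s,0)$ to $(0,T)$, where $1\le W\le L$. For $0\le y\le L$ put
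\[
J=h_T(0)-h_0(-s-2W),\qquad\bar J=h_0(y-s+2W)-h_T(y).
\]
Then $\big(J,(h_T(x)-h_T(0))_{0\le x\le y},\bar J\big)$ is within Wasserstein distance $\delta^c\sqrt L$ of a triple with independent components, the same first and last marginals, and a Brownian middle component of drift $\lambda$.
\end{lemma}

\begin{proof}
Include the two bottom points in the preceding argument. Closing the gaps between top points replaces the middle component by an independent Brownian motion. It leaves the pair $(J,\bar J)$ corresponding to $y=0$. In particular, the law of this pair is the same for all $y=O(L)$, up to the stated error. For $y=10W$, the two variables are w.o.p.\ determined by disjoint sets of weights.
\end{proof}

\subsection{Curvature and localization: Proof of Theorem \ref{thm:curvature}}

Fix $\lambda_0\in[3/4,5/4]$. Given a direction $v$, let $\mathrm L(T,W)$ denote the following statement. For every drift with $|\lambda-\lambda_0|\le W/(4T)$ and every $T'\le\delta^{-A}$, all $1$-optimal paths to $(0,T')$ stay within $\prec W$ of the line $x=-v(T'-t)$ in their top $\min(T,T')$ rows.

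This statement implies a fluctuation bound. For $r\le T$, the variable $h_r(0)-h_0(-rv)$ and its translate by $\Lambda W$ are w.o.p.\ determined by disjoint sets of weights. Their difference is $\prec\sqrt W$ by Theorem \ref{thm:brownian}(a). Hence
\begin{equation}\label{eq:fluct}
h_r(0)-h_0(-rv)-e_r(\lambda)-\lambda rv\prec\sqrt W .
\end{equation}

\begin{lemma}\label{lem:induction}
There is $c>0$ such that, for each $t\le\delta^{-A}$, there are $v=\lambda_0^{-2}+O(\delta^c)$ and $\kappa=\lambda_0^{-3}+O(\delta^c)$ for which $\mathrm L(t,t^{2/3})$ holds and
\begin{equation}\label{eq:quadratic}
e_t(\lambda_0+\eta)-e_t(\lambda_0)+tv\eta-t\kappa\eta^2\prec t^{4/3}|\eta|^3+\delta^{1/4}t^{1/3}.
\end{equation}
Here $|\eta|\le\delta^{\e}t^{-1/3}$, for any fixed $\e>0$.
\end{lemma}

\begin{proof}
Let $\gamma\le1/20$ be an exponent valid in Theorem \ref{thm:brownian}(b).

\medskip\noindent\textit{Step 1: improving localization.}
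Assume $\mathrm L(t,t^{2/3})$, and let $T\ge t$. Applying it to consecutive slabs gives $\mathrm L(T,W)$ with $W=Tt^{-1/3}$. Suppose also that, whenever $r\le T$ is a multiple of $t$ and $|\eta|\le T^{-1/4}t^{-1/12}$,
\begin{equation}\label{eq:means}
e_r(\lambda_0+\eta)-e_r(\lambda_0)+rv\eta\prec T\eta^2+T^{1/3}.
\end{equation}
We show that $\mathrm L(T,W)$ implies $\mathrm L(T,W')$, where $W'=T^{1/2}W^{1/4}$, as long as $W\ge\delta^{-\e}T^{2/3}$.

Fix such an $r$, and put $y_0=-rv$. Let $Q(y)$ be the passage time through the top $r$ rows from column $y$ to column $0$, plus $\lambda_0(y-y_0)$. Place fresh Brownian data below these rows. By \eqref{eq:fluct} and \eqref{eq:means}, there is a number $E_r$ such that
\begin{equation}\label{eq:variational}
\max_{|y-y_0|\le\Lambda W}\{Q(y)+\eta(y-y_0)\}-E_r\prec\sqrt{\Lambda W},\qquad|\eta|\le W'/T .
\end{equation}
Here we used $W'^2/T=\sqrt W$. Now let the actual drift be $\lambda_0+\eta$, with $|\eta|\le W'/(4T)$. By Theorem \ref{thm:brownian}(a), the profile $h_{T'-r}$ is linear on this window up to $\prec\sqrt{\Lambda W}$. So the column $y$ used by a $1$-optimal path nearly attains the maximum in \eqref{eq:variational}. Comparison with the two slopes $\pm W'/T$ gives
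\[
(W'/T)\,|y-y_0|\prec\sqrt{\Lambda W}.
\]
Since $\e$ is arbitrary, $y-y_0\prec W'$. The rows between multiples of $t$ are controlled by $\mathrm L(t,t^{2/3})$.

Each repetition takes the fourth root of $W/T^{2/3}$. Finitely many repetitions reach any prescribed $\e$, so $\mathrm L(T,T^{2/3})$ holds.

\medskip\noindent\textit{Step 2: the initial scales.}
For $T\le\delta^{-1/4}$, the coupling and (B2) give $e_T(\lambda)-T/\lambda\prec T\sqrt\delta$. This gives \eqref{eq:quadratic} and \eqref{eq:means} with $v=\lambda_0^{-2}$ and $\kappa=\lambda_0^{-3}$. Lemma \ref{lem:steep} gives $\mathrm L(1,1)$. Apply Step 1 with $t=1$.

\medskip\noindent\textit{Step 3: increasing the scale.}
Let $T>\delta^{-1/4}$, $R=\lfloor\delta^{-\gamma/8}\rfloor$ and $t=\lfloor T/R\rfloor$. Assume the lemma at $t$. The variable $h_{(k+1)t}(0)-h_{kt}(-tv)$ is w.o.p.\ a Lipschitz function of the increments of $h_{kt}$ on a window of length $\Lambda t^{2/3}$, and of an independent slab. Theorem \ref{thm:brownian}(b) therefore gives
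\begin{equation}\label{eq:additive}
e_{kt}(\lambda)-ke_t(\lambda)\prec k\delta^\gamma t^{1/3},\qquad|\lambda-\lambda_0|\le t^{-1/3}/4 .
\end{equation}
Together with \eqref{eq:quadratic}, this implies \eqref{eq:means}. So Step 1 gives $\mathrm L(T,T^{2/3})$.

Restrict the maximum defining $Z=h_T(0)-h_0(-Tv)$ to a window of length $L=\Lambda T^{2/3}$ about $-Tv$. Changing the drift by $\eta$ multiplies the law on this window by $\exp(\eta\xi-\eta^2L/2)$, where $\xi$ is a centered Gaussian of variance $L$. By \eqref{eq:fluct}, the third derivative of $\E Z$ in $\eta$ is $\prec L^2$ for $|\eta|\le L^{-1/2}$. Taylor's theorem gives \eqref{eq:quadratic} at $T$, with some coefficients $v',\kappa'$.

Compare this expansion with $Re_t$ at $\eta=\pm\delta^{\gamma/4}T^{-1/3}$, using \eqref{eq:additive}. The leftover $T-Rt<R$ rows contribute $\prec R$ by Lemma \ref{lem:steep}. We obtain
\[
\kappa'-\kappa\prec\delta^{\gamma/4},\qquad v'-v\prec\delta^{\gamma/4}T^{-1/3}.
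\]
Thus $\mathrm L(T,T^{2/3})$ also holds with $v'$. Only a bounded number of scale increases is needed, which proves the lemma.
\end{proof}

Lemma \ref{lem:centering} in Appendix \ref{app:centering} shows that
\begin{equation}\label{eq:centering}
e_t(\lambda)-tf(\lambda)\prec\delta^ct^{1/3},\qquad\lambda\in[3/4,5/4],\quad t\le\delta^{-A}.
\end{equation}
Taking $t=1$ gives $f(\lambda)-1/\lambda\prec\delta^c$. By convexity, $\lambda_*-1\prec\delta^{c/2}$.

Apply Lemma \ref{lem:induction} with $\lambda_0=\lambda_*$, and replace $e_t$ by $tf$ in \eqref{eq:quadratic}. Test the minimality of $f(\lambda_*)+\lambda_*$ at $\eta=\pm\delta^{c/2}t^{-1/3}$. After decreasing $c$, this gives
\[
v-1\prec\delta^ct^{-1/3},\qquad\kappa-1\prec\delta^c .
\]
The localization and fluctuation claims of Theorem \ref{thm:curvature} follow.

For the expansion, use \eqref{eq:quadratic} at the smaller scale $\lfloor\delta^bt\rfloor$, with $b$ small compared with $a$ and $c$. For $|\eta|\le\delta^{-b/30}t^{-1/3}$, its cubic term contributes $\prec\delta^{7b/30}t^{1/3}$ to $tf(\lambda_*+\eta)$. The other errors are smaller. Finally, \eqref{eq:centering} transfers the expansion to $e_t$. \qed

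\subsection{Exchanging slabs: Proof of Theorem \ref{thm:comparison}}

Let $R=\lfloor\delta^{-b}\rfloor$, where $b$ is small compared with $a$ and with the preceding exponents $c$. We take $\e$ small compared with $b$. By Lemma \ref{lem:steep} and Theorem \ref{thm:brownian}(a), discarding fewer than $R$ rows changes the profile by $\prec R=o(n^{1/3})$. So assume $n=R\ell$.

Work in the units of $\cL_\ell$. Then $\cL_n$ is a composition of $R$ independent slabs $\cL_\ell$, with space rescaled by $R^{2/3}$ and height by $R^{1/3}$. The same holds for $\cB_n$.

Let $\phi$ be a standard Brownian motion, and let $\phi'$ be its output from one slab of either type. We restrict paths to distance $\Lambda$ from the characteristic line. By Theorem \ref{thm:curvature}, this w.o.p.\ changes nothing, and $\phi'(x)-\phi(x)\prec1$. If the input has drift $\eta$, with $|\eta|\le1/4$, then
\begin{equation}\label{eq:flux}
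\E[\phi'(0)-\phi(0)]=\eta^2+O(\delta^c).
\end{equation}
Lemma \ref{lem:stairs} also applies. For the Brownian slab, these facts follow from (B2), Step 2 of Lemma \ref{lem:induction}, and Lemma \ref{lem:stairs}. Apply the last two to Gaussian weights with a much finer mesh $\delta^C$ and $\lambda_0=1$.

Put $M=\Lambda^8$ and $D=\Lambda^9$. W.o.p., any two values of $\phi$ or $\phi'$ at distance at most $M$ differ by at most $D$.

\begin{lemma}\label{lem:excursion}
For $0\le y\le R^3$, the laws of
\[
\big(\phi'(M)-\phi(0),\ (\phi'(M+x)-\phi'(M))_{0\le x\le y},\ \phi(y+2M)-\phi'(y+M)\big)
\]
for the two slabs are within Wasserstein distance $R^C\delta^c$.
\end{lemma}

\begin{proof}
Put $J=\phi'(2\Lambda)-\phi(0)$ and $\bar J=\phi(4\Lambda)-\phi'(2\Lambda)$. Clip both at $\pm\Lambda^2$, which w.o.p.\ has no effect. They depend on the input only through $[0,4\Lambda]$. Giving the input drift $\eta$ therefore tilts their law by $e^{\eta(J+\bar J)}$.

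By Lemma \ref{lem:stairs}, $J$ and $\bar J$ are nearly independent. For $|\eta|\le\Lambda^{-2}$, computing the tilted mean of $J$ and using \eqref{eq:flux} gives
\[
\frac{d}{d\eta}\log\E e^{\eta J}=2\Lambda\eta+\eta^2+O(\Lambda^C\delta^c).
\]
So the moment generating functions of $J$ for the two slabs differ by $O(\delta^c)$ on this interval, after decreasing $c$. They are analytic and bounded by $e$ on the disc of radius $\Lambda^{-2}$. By the two-constants theorem, they differ by a positive power of $\delta$ on the disc of half that radius.

Add an independent Gaussian of variance $M-2\Lambda$ to $J$. Its Fourier transform is negligible outside the smaller disc. Fourier inversion shows that the two resulting laws are within a power of $\delta$ in total variation. The same argument applies to $\bar J$, with $-\eta^2$ in place of $\eta^2$. By Lemma \ref{lem:stairs}, the required triple is close to one made of these two smoothed variables and a Brownian motion, all independent.
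\end{proof}

Let $\psi$ equal $1$ on $(-\infty,-1]$, equal $0$ on $[0,\infty)$, and be linear in between. Consider a lower barrier $\mathsf a$ and an upper barrier $\mathsf b$, equal to $-\infty$ and $+\infty$ outside $[-2R^2,2R^2]$. Define their envelopes
\[
\tilde{\mathsf a}(x)=\sup_y\Big\{\mathsf a(y)-\frac{2D|x-y|}{M}\Big\},\qquad
\tilde{\mathsf b}(x)=\inf_y\Big\{\mathsf b(y)+\frac{2D|x-y|}{M}\Big\}.
\]
Normalize $\phi$ to vanish at $-2R^2-M$.

\begin{lemma}\label{lem:barriers}
If $\tilde{\mathsf b}-\tilde{\mathsf a}\ge30D$ everywhere, then the expectations of
\begin{equation}\label{eq:survival}
\psi\big(\sup(\phi'-\mathsf b)\big)\,\psi\big(\sup(\mathsf a-\phi)\big)
\end{equation}
for the two slabs differ by at most $R^C\delta^c$.
\end{lemma}

\begin{proof}
Explore from $-2R^2-M$ to the right in steps of length $M$, starting with $\phi$. At each grid point $x$, draw an independent uniform variable $U\in[0,1]$.
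\begin{itemize}
\item While reading $\phi$, switch to $\phi'$ if $\phi(x)-\tilde{\mathsf b}(x)>-10D+U$.
\item While reading $\phi'$, switch to $\phi$ if $\phi'(x)-\tilde{\mathsf b}(x)<-20D+U$.
\end{itemize}
A switch skips the next step and reads the new profile from $x+M$ onwards.

W.o.p., one step changes the height of either profile relative to $\tilde{\mathsf b}$ by at most $3D$. So wherever $\phi'$ is unread and $\mathsf b$ is finite, $\phi'-\tilde{\mathsf b}<-1$. Wherever $\phi$ is unread, $\phi-\tilde{\mathsf b}\ge-26D$, and hence $\phi-\tilde{\mathsf a}>1$. Thus \eqref{eq:survival} is w.o.p.\ a function of the values that were read.

The slab has range $\Lambda\ll M$. At the start of an excursion to $\phi'$, the subsequent input increments and the part of the slab that will be used are therefore independent of the past exploration. Given its starting and ending steps, the excursion reads exactly a triple from Lemma \ref{lem:excursion}. The probability of each switching decision is a $1$-Lipschitz function of the current height.

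Now change the type of slab for excursions starting at one grid point at a time. Condition on the past, sum over the possible ending steps, and average over the future. Each resulting functional of the triple has Lipschitz constant at most $R^C$. There are at most $R^C$ terms, so Lemma \ref{lem:excursion} finishes the proof.
\end{proof}

We now exchange the slabs one at a time. Fix points $y_j,x_j$ and numbers $a_j,b_j$, rescaled to the present units. Let $\phi_0$ be the Brownian input. Let $\phi^{(k)}$ be its output from $k$ Brownian slabs followed by $R-k$ lattice slabs, and put
\[
Z_k=\max_j\{\phi^{(k)}(x_j)-b_j\}+\max_j\{a_j-\phi_0(y_j)\}.
\]
Translate all the $y_j$ by $sM$, where $s$ is uniform on $\{1,\dots,\lceil\sqrt R\rceil\}$. This changes $Z_0$ and $Z_R$ by $o(R^{1/3})$ in $L^1$.

To compare $Z_k$ with $Z_{k+1}$, let $\phi$ be the output of the first $k$ slabs. It has exactly Brownian increments. By the inversion formula in (B2), both variables have the form
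\[
X_++X_-,\qquad X_+=\sup(\phi'+\rho^+),\quad X_-=\sup(\rho^--\phi).
\]
Here $\phi'$ is the output of the slab being exchanged. The function $\rho^+$ comes from the later slabs, and $\rho^-$ comes from the dual Brownian rows. These two functions, the exchanged slab and the increments of $\phi$ are mutually independent. By localization, we may restrict $\rho^\pm$ to windows of radius $R^2$, translating the window for $\rho^-$ along with the $y_j$.

Let $\vartheta$ be a smooth probability density of compact support. Consider
\begin{equation}\label{eq:test}
R^{-2/3}\iint\psi(X_+-c_1)\,\psi(X_--c_2)\,\vartheta\big(R^{-1/3}(c_1+c_2)\big)\,dc_1\,dc_2 .
\end{equation}
This is a function of $Z=X_++X_-$, equal to $\int(r-R^{-1/3}Z)^+\vartheta(r)\,dr+O(R^{-1/3})$. W.o.p.\ only $|c_1|,|c_2|\le R^C$ contribute. Condition on $\rho^\pm$, and put $\mathsf b=c_1-\rho^+$ and $\mathsf a=\rho^--c_2$. The pairs $(c_1,c_2)$ covered by Lemma \ref{lem:barriers} give a total difference of at most $R^C\delta^c$.

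For any other pair, there are $y_+,y_-$ with
\[
\mathsf b(y_+)-\mathsf a(y_-)+2D|y_+-y_-|/M<30D .
\]
If the integrand is nonzero for either slab, then $\mathsf a\le\phi\le\mathsf b+D$ w.o.p. It follows that $|y_+-y_-|\le32M$, and that $y_\pm$ is within $CD$ of maximizing $\rho^\pm\pm\phi$. It also confines each of $c_1,c_2$ to an interval of length $CD$.

For $z\in M\Z$, let $E_z^\pm$ be the event
\[
\sup_y\big\{\rho^\pm(y)\pm(\phi(y)-\phi(z))\big\}\le\sup_{|y-z|\le40M}\rho^\pm(y)+C'D,
\]
with $C'$ large. The remaining pairs contribute at most
\[
CD^2R^{-2/3}\sum_z\Prob(E_z^+\cap E_z^-).
\]
Given $\rho^\pm$, the two events are monotone in opposite directions in $\phi-\phi(z)$. This Gaussian process has nonnegative covariances, so the events are negatively correlated \cite{P}.

Moreover, for any deterministic $\rho^\pm$ we have $\sum_z\Prob(E_z^\pm)\le\Lambda^C$. Indeed, add to $\pm\phi$ a tent at $z$ of height $10C'D$ and width $CD^2$. Its Cameron--Martin density is w.o.p.\ at most $\Lambda$. On $E_z^\pm$ it forces the maximizer into the tent, and a given point lies in at most $\Lambda^C$ tents.

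The translation by $sM$ translates the law of $\rho^-$ and does not affect $\rho^+$. Averaging over $s$ therefore gives
\[
\sum_z\Prob(E_z^+\cap E_z^-)\le\Lambda^CR^{-1/2}.
\]
Summing over the $R$ exchanges, the expectation of \eqref{eq:test} changes by at most
\[
\Lambda^CR\cdot R^{-2/3}\cdot R^{-1/2}+R^C\delta^c=o(1).
\]

Return to the units of Theorem \ref{thm:comparison}, and let $\vartheta$ concentrate at $0$. We conclude that the expectation of
\[
\Big(\min_j\{b_j-\cL_n\fh(x_j)\}-\max_j\{a_j-\fh(y_j)\}\Big)^+
\]
differs by $o(1)$ from its Brownian counterpart, for all $a_j,b_j$. This expectation is the mass of an orthant for the law of $(\fh(y_j),\cL_n\fh(x_j))$ translated by a common Lebesgue-distributed constant. Inclusion--exclusion gives the same comparison for boxes, and hence for compactly supported continuous functions of the coordinate differences. Include $y_1=0$, where $\fh$ vanishes. Tightness of the Brownian vector, from (B4), completes the proof. \qed

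\subsection{Point-to-point passage times: Proof of Theorem \ref{thm:main}}

Take $\delta=n/N$. The hypotheses give $\delta^{-a'}\le n\le\delta^{-A}$ for some fixed $a',A>0$.

Let $\beta$ be a tent of height $H$ centered at $y$. The Cameron--Martin density of $\fh+\beta$ depends on three values of $\fh$ and is square integrable. So Theorem \ref{thm:comparison} also holds with input $\fh+\beta$.

The variable $\cB_n(\fh+\beta)(x)$ is at least $H+\fh(y)+\cB_n(y,x)$, and the last two terms are tight by (B3). On the other hand, $\cL_n\fh(x)$ is tight. If $\cL_n(\fh+\beta)(x)$ has a maximizer outside the tent, it is at most $\cL_n\fh(x)$. Therefore
\begin{equation}\label{eq:tent}
\lim_{H\to\infty}\liminf_{N\to\infty}\Prob\big(\text{all maximizers for $\cL_n(\fh+\beta)(x)$ lie in the tent}\big)=1,
\end{equation}
uniformly in the fixed width of the tent.

Next we show that $y\mapsto\cL_n(y,x)$ is asymptotically equicontinuous in probability near $0$. Rotating the lattice by $180^\circ$, the preceding results apply to
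\[
V_\beta(y)=\sup_{x'}\{\cL_n(y,x')+\fh(x')+\beta(x')\}.
\]
Take a high tent on $[x+1,x+3]$. By \eqref{eq:tent} and the ordering of maximizers, with probability close to one every $y\ge-1$ has a maximizer to the right of $x$. Crossing paths then gives
\[
\cL_n(y',x)-\cL_n(y,x)\le V_\beta(y')-V_\beta(y),\qquad-1\le y<y'\le1 .
\]
A tent on the left of $x$ gives the corresponding lower bound. The increments of $V_0$ converge to Brownian motion by Theorem \ref{thm:brownian}(b). The law of $V_\beta$ has a density with respect to that of $V_0$ which is bounded in $L^2$, uniformly in $N$. This proves equicontinuity.

Finally, center a tent of height $H$ and width $\theta$ at $0$. By \eqref{eq:tent} and equicontinuity,
\[
\cL_n(\fh+\beta)(x_j)-H-\cL_n(0,x_j)\to0
\]
in probability when we let $N\to\infty$, then $\theta\to0$, then $H\to\infty$. The same argument applies to $\cB_n$. Theorem \ref{thm:comparison} and (B3) now give
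\[
\cL_n(0,2x)\Longrightarrow\mathcal A(x)-x^2
\]
in finite-dimensional distributions.

Legendre duality, convexity of $f$ and Theorem \ref{thm:curvature} give
\[
g(n+2xn^{2/3},n)=g(n,n)+2\lambda_*xn^{2/3}-(x^2+o(1))\,n^{1/3}.
\]
In the original units, $n^{1/3}$ becomes $\sigma\delta^{-1/2}n^{1/3}=\sigma N^{1/2}n^{-1/6}$. This proves the theorem. \qed

\appendix

\section{Brownian last-passage percolation}\label{app:brownian}

In the Brownian model each row is an independent standard two-sided Brownian motion, and a path collects the increments along its runs. We use the following results.
\begin{enumerate}
\item[(B1)] The passage time across $t$ rows and horizontal length $x$ has the law of $\sqrt x$ times the largest eigenvalue of a $t\times t$ GUE matrix \cite{Ba,GTW}. That eigenvalue differs from $2\sqrt t$ by a variable with uniformly Gaussian tails.
\item[(B2)] Let $h$ be a Brownian motion of drift $\lambda>0$, and let $B$ be an independent row. Put
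\[
h'(x)=\sup_{y\le x}\{h(y)+B(x)-B(y)\},\qquad B'=B+h-h'.
\]
The increments of $h'$ and $B'$ are those of independent Brownian motions of drifts $\lambda$ and $0$, and $h'(x)-h(x)$ is exponential with mean $1/\lambda$ \cite{OY}. One also has
\[
h(x)=\inf_{y\ge x}\{h'(y)-B'(y)+B'(x)\};
\]
the infimum is attained at the first $y\ge x$ with $h'(y)=h(y)$. By iteration, the input to any number of rows is recovered from the output and from dual rows that are independent of the output's increments.
\item[(B3)] $\cB_n(0,2x)\Longrightarrow\mathcal A(x)-x^2$ as $n\to\infty$ \cite{CH,DOV}.
\item[(B4)] For a standard two-sided Brownian motion $\fh$ and each $x$, the variables $\cB_n\fh(x)$ are tight \cite{FSW}.
\end{enumerate}

\section{Identifying the centering}\label{app:centering}

\begin{lemma}\label{lem:centering}
The estimate \eqref{eq:centering} holds.
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:induction} with $2A+10$ in place of $A$, and with $\lambda_0=\lambda$. Apply \eqref{eq:additive} at $t,Rt,R^2t,\dots$, up to a scale $T\ge\delta^{-2A-9}$. This gives
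\[
e_t(\lambda)/t-e_T(\lambda)/T\prec\delta^ct^{-2/3}.
\]
It remains to prove that $e_T(\lambda)-Tf(\lambda)\prec\sqrt T$.

Let
\[
Z(y)=\max_{x\ge y}\{G((y,1),(x,T))-\lambda(x-y)\}.
\]
After rotation, this is the maximum defining $h_T(0)$ with the Brownian part of $h_0$ removed. In both problems the maximizer is at distance $\prec T$, by \eqref{eq:crude}. Hence \eqref{eq:fluct} gives $Z(y)-e_T(\lambda)\prec\sqrt T$. Concatenating optimal paths in successive slabs shows that $Tf(\lambda)\ge\E Z(0)$.

For the reverse bound, it suffices to consider directions $x\le C$ in the definition of $f$, because $g(x,1)\le C\sqrt x$ for $x\ge1$ \cite{M04}. Cut a path into $k$ slabs of $T$ rows. Its weight minus $\lambda$ times its displacement is at most a sum of variables $Z$, one from each slab.

Replace each $Z$ by its maximum over the interval of length $T$, in a fixed grid, that contains its starting point. Let $p(s)$ be the probability that this maximum exceeds $e_T(\lambda)+\Lambda\sqrt T+s$. Then $\int_0^\infty\sqrt{p(s)}\,ds$ is negligible.

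We use the lattice-animal argument of \cite{M02}. There are at most $(Ck/j)^{2j}$ ways to choose $j$ slabs and a nondecreasing sequence of intervals in them. Different slabs are independent. So the probability that some path meets $j$ excesses larger than $s$ is at most $(Ck\sqrt{p(s)}/j)^{2j}$. The expected maximal number of such excesses is therefore at most $Ck\sqrt{p(s)}$. Integrate over $s$, divide by $k$, and let $k\to\infty$. This gives $Tf(\lambda)\le e_T(\lambda)+\Lambda\sqrt T+1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} I.~Alevy and A.~Krishnan, Negative correlation of adjacent Busemann increments, arXiv:2102.06337.
\bibitem{AB} S.~Armstrong and A.~Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.
\bibitem{BS} J.~Baik and T.~Suidan, A GUE central limit theorem and universality of directed first and last passage site percolation, Int. Math. Res. Not. (2005).
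\bibitem{BCS} M.~Bal\'azs, E.~Cator and T.~Sepp\"al\"ainen, Cube root fluctuations for the corner growth model associated to the exclusion process, Electron. J. Probab. 11 (2006).
\bibitem{Ba} Yu.~Baryshnikov, GUEs and queues, Probab. Theory Related Fields 119 (2001).
\bibitem{BM} T.~Bodineau and J.~B.~Martin, A universality property for last-passage percolation paths close to the axis, Electron. Commun. Probab. 10 (2005).
\bibitem{CP} E.~Cator and L.~P.~R.~Pimentel, On the local fluctuations of last-passage percolation models, Stochastic Process. Appl. 125 (2015).
\bibitem{CH} I.~Corwin and A.~Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).
\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag, The directed landscape, Acta Math. 229 (2022).
\bibitem{FSW} P.~L.~Ferrari, H.~Spohn and T.~Weiss, Brownian motions with one-sided collisions: the stationary case, Electron. J. Probab. 20 (2015).
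\bibitem{GTW} J.~Gravner, C.~A.~Tracy and H.~Widom, Limit theorems for height fluctuations in a class of discrete space and time growth models, J. Stat. Phys. 102 (2001).
\bibitem{GQ} Y.~Gu and J.~Quastel, Integration by parts and invariant measure for KPZ, preprint (2024).
\bibitem{GQX} Y.~Gu, J.~Quastel and T.~Xian, Height function covariance and point-to-line coalescence in the directed landscape, arXiv:2611.33444.
\bibitem{JRS} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.
\bibitem{J} K.~Johansson, Shape fluctuations and random matrices, Comm. Math. Phys. 209 (2000).
\bibitem{M02} J.~B.~Martin, Linear growth for greedy lattice animals, Stochastic Process. Appl. 98 (2002).
\bibitem{M04} J.~B.~Martin, Limiting shape for directed percolation models, Ann. Probab. 32 (2004).
\bibitem{N} C.~M.~Newman, A surface view of first-passage percolation, Proc. ICM (Z\"urich, 1994), Birkh\"auser, 1995.
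\bibitem{OY} N.~O'Connell and M.~Yor, Brownian analogues of Burke's theorem, Stochastic Process. Appl. 96 (2001).
\bibitem{OA} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint (2026), github.com/openai/math.
\bibitem{P} L.~D.~Pitt, Positively correlated normal variables are associated, Ann. Probab. 10 (1982).
\bibitem{QS} J.~Quastel and S.~Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, J. Amer. Math. Soc. 36 (2023).
\bibitem{Sa} A.~I.~Sakhanenko, Estimates in an invariance principle, Trudy Inst. Mat. (Novosibirsk) 5 (1985).
\end{thebibliography}

\end{document}
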